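\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newcommand{\proof}{\noindent{\sc Proof: }}
\newcommand{\qed}{{\sc Q.e.d.}\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H^2}
\newcommand{\EE}{\mathbb E}
\newcommand{\T}{\mathcal T}
\newcommand{\Q}{\mathcal Q}
\newcommand{\sld}{PSL(2,\mathbb R)}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\mk}{\mathfrak}
\begin{document}
\title{Frenet Curves, Bounded Differentials\\ and the Universal Hitchin Component}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $G$ be the group of real points of a split simple adjoint group of rank $l$, and let $d_1,\ldots,d_l$ be the degrees of its basic invariant polynomials. The main example is $PGL(n,\R)$, with degrees $2,\ldots,n$. A harmonic map from a Riemann surface to the symmetric space $X$ of $G$ carries holomorphic differentials of these degrees. They give the first description of the Hitchin component \cite{H}.

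\begin{theorem}\label{hitchin}{\sc [Hitchin]}
Let $S$ be a closed Riemann surface of genus at least $2$. The differentials of the equivariant harmonic map identify the Hitchin component of $S$ with $\bigoplus_j H^0(S,K_S^{d_j})$.
\end{theorem}

The second description is due to F. Labourie for $PGL(n,\R)$ \cite{L}, and to V. Fock and A. Goncharov in general \cite[Theorems 1.15 and 7.2]{FG}.

\begin{theorem}\label{lfg}{\sc [Labourie, Fock--Goncharov]}
Every Hitchin representation admits an equivariant positive curve from $\partial_\infty\pi_1(S)$ to the flag manifold of $G$.
\end{theorem}

For $PGL(n,\R)$, positive curves are the osculating flags of Frenet curves in projective space. Neither these curves nor holomorphic differentials need a group in order to make sense. Labourie therefore proposed to view the space of Frenet curves as a {\em universal Hitchin component}, and asked how the components of closed surfaces sit inside it \cite[Section 1.2]{L}. The model is the case $n=2$, where the answer comes from a theorem of T. Wan \cite{W} and from V. Markovic's proof of the Schoen conjecture \cite{M}.

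\begin{theorem}{\sc [Wan, Markovic]}
The Hopf differential of the harmonic extension identifies the universal Teichm\"uller space with the space of bounded holomorphic quadratic differentials on the hyperbolic plane.
\end{theorem}

We prove the corresponding statement for every split group. Call a positive curve {\em quasisymmetric} if its reparametrisations by $\sld$ form a relatively compact family modulo $G$. Let $\T$ be the space of quasisymmetric positive curves modulo $G$. Let $\Q$ be the Banach space of tuples of holomorphic differentials on $\HH$, of degrees $d_1,\ldots,d_l$, which are bounded for the hyperbolic metric.

\begin{theorem}\label{mainA}
Every quasisymmetric positive curve has a unique harmonic extension from $\HH$ to $X$. The differentials of this extension define a $\sld$-equivariant homeomorphism from $\T$ onto $\Q$.
\end{theorem}

Thus the universal Hitchin component is a Banach space, and the Hitchin components of closed hyperbolic surfaces are linear subspaces of it. Taking fixed points extends Theorems \ref{hitchin} and \ref{lfg} to all hyperbolic surfaces and orbifolds, including those of infinite type. The proof also gives an estimate for closed surfaces in which neither the genus nor the injectivity radius appears.

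\begin{theorem}\label{mainB}
Let $\Gamma$ be any Fuchsian group. The $\Gamma$-equivariant quasisymmetric positive curves, modulo $G$, are parametrised by the bounded differentials $q$ on $\HH/\Gamma$. The corresponding representation $\rho$ is discrete and faithful. If $\gamma\in\Gamma$ is hyperbolic of length $\ell$, each simple root takes a value between $\ell/C$ and $C\ell$ on the Jordan projection of $\rho(\gamma)$. The constant $C$ depends only on $G$ and on an upper bound for $\Vert q\Vert$.
\end{theorem}

We give two more consequences. In the second one, no growth condition is imposed.

\begin{theorem}\label{mainC}
Every positive curve is a uniform limit of limit curves of Hitchin representations of closed surface groups. For a quasisymmetric curve, these can be chosen uniformly quasisymmetric.
\end{theorem}

\begin{theorem}\label{mainD}
Let $S$ be a Riemann surface with non abelian fundamental group. Every tuple of holomorphic differentials on $S$ of degrees $d_1,\ldots,d_l$ comes from an equivariant harmonic map of Hitchin type whose holonomy is discrete and faithful.
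\end{theorem}

Each side of Theorem \ref{mainA} has been studied for $PGL(n,\R)$. Q. Li and T. Mochizuki \cite{LM} solved Hitchin's equation in the Hitchin section over open hyperbolic surfaces, and proved the uniqueness of the bounded solution for bounded differentials. J. M. Riestenberg and P. Smillie \cite{RS} introduced the space $\T$ and constructed the harmonic extensions, by means of a criterion which they call stability. For that group, Section \ref{ext} is in substance due to Riestenberg and Smillie, and Propositions \ref{apriori} and \ref{unique} to Li and Mochizuki. We include proofs because we need all split groups. In rank 2, and for vanishing quadratic differential, the relation between bounded differentials and boundary curves was studied by Y. Benoist and D. Hulin through affine spheres \cite{BH1}. See also the work of Labourie and J. Toulisse on maximal surfaces \cite{LT}.

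The main new step goes from bounded differentials to a curve. To our knowledge it was not known, even for $PGL(4,\R)$, that the harmonic map attached to arbitrary bounded differentials is a quasi-isometric embedding. We approximate the differentials by periodic ones, and we bound the quasisymmetry of the curves of Theorem \ref{lfg} independently of the surface. A Lipschitz bound on the harmonic map is not enough for this: already for $n=2$, a very short geodesic can be shrunk by a large factor using a map with small Lipschitz constant. Our estimate, Theorem \ref{estimate}, combines positivity with a drift along a random sequence of nested intervals.

\subsection{Description of the article}
\begin{itemize}
\item \ref{curves}: {\bf Positive curves.} We describe a positive curve by $l$ increasing functions and attach to it an explicit map from $\HH$ to $X$.
\item \ref{type}: {\bf Harmonic maps of Hitchin type.} We define the Hitchin section without reference to a group.
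\item \ref{state}: {\bf Statement of the main results.}
\item \ref{past}: {\bf Passing a flag.} Along most nested sequences of intervals, the explicit map moves away from any given point. This is where positivity is used.
\item \ref{ext}: {\bf Harmonic extensions.} We go from curves to harmonic maps.
\item \ref{bounded}: {\bf Bounded differentials.} We collect the consequences of Hitchin's equation.
\item \ref{core}: {\bf The main estimate.} We prove Theorem \ref{estimate}.
\item \ref{end}: {\bf Proofs of the main results.}
\item \ref{app}: {\bf Appendix: two lemmas.}
\end{itemize}

\subsection{Further discussion and questions}
Nothing in this paragraph is used later.

\subsubsection{Hill operators}
Labourie also asked whether his curves solve a differential equation in a weak sense. By Proposition \ref{miura}, a point of $\T$ is an $l$-tuple of normalised quasisymmetric homeomorphisms $\psi_i$ of $\R$. For $PGL(n,\R)$, the coordinates of the Frenet curve span the solutions of
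$$
d\Big(\frac{d}{d\psi_1}\cdots\frac{d}{d\psi_{n-1}}\,y\Big)=0.
$$
This is the classical P\'olya factorisation of a disconjugate operator, with measures as coefficients. Theorem \ref{mainA} matches the operators whose measures are doubling with the bounded differentials $(q_2,\ldots,q_n)$.

\subsubsection{K\"ahler geometry}
Theorem \ref{mainA} gives $\T$ a complex structure invariant under $\sld$. We do not construct a K\"ahler structure invariant under all quasisymmetric reparametrisations, so this question of \cite{L} is not settled here. Uniqueness of minimal surfaces cannot provide one in rank at least 3 \cite{SS}.

\subsubsection{Other groups}
We only treat split groups. One expects a similar correspondence between $\Theta$-positive curves \cite{GLW} and bounded versions of the Cayley components \cite{BCGGO}.

\section{Positive curves}\label{curves}

\subsection{Notations}
Write $X=G/K$, with base point $o$. Let $A=\exp\mk a$ be the identity component of a maximal split torus whose flat contains $o$. Let $\alpha_1,\ldots,\alpha_l$ be the simple roots, $e_i$ simple root vectors, and $\mk a^+$ the closed Weyl chamber. Let $U$ and $U^-$ be the opposite maximal unipotent subgroups, and $F_+$ and $F_-$ the flags which they fix. The flags transverse to $F_-$ are those of $U^-F_+$. Let $\chi_i:U\to\R$ be the homomorphisms defined by $\chi_i(\exp te_j)=\delta_{ij}t$.

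Let $U_{\geq0}$ be the semigroup generated by the elements $\exp(te_i)$ with $t\geq0$, and let $U_{>0}$ be its interior. We use the following results of G. Lusztig \cite{Lu}.
\begin{itemize}
\item[(P1)] $U_{\geq0}$ is closed, and each of its elements is a product of at most $\dim U$ generators.
\item[(P2)] A product of $\dim U$ elements of $U_{\geq0}$, on each of which all the $\chi_i$ are positive, belongs to $U_{>0}$.
\item[(P3)] If $v\in U_{>0}$, then $vF_-$ is transverse to $F_-$.
\end{itemize}
Property (P2) comes from the multiplication rule for the cells of $U_{\geq 0}$: each factor raises the dimension of the cell until the open cell is reached. By (P1), the set $U_1=\{v\in U_{\geq0}:\ \chi_i(v)\leq1 \hbox{ for all } i\}$ is compact. For $v\in U_{\geq0}$ and $Y\in\mk a$,
\begin{equation}\label{scale}
\chi_i(v)\leq e^{\alpha_i(Y)}\ \hbox{ for all } i\quad\Longrightarrow\quad v\in\exp(Y)\,U_1\exp(-Y).
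\end{equation}
In particular, when the $\chi_i(v)$ are bounded,
\begin{equation}\label{horizontal}
\log v=\sum_i\chi_i(v)e_i+O\big(\max_i\chi_i(v)^2\big).
\end{equation}

A tuple of flags is {\em positive} if it is the image under an element of $G$ of a tuple $(F_+,F_-,v_1F_-,v_1v_2F_-,\ldots)$ with $v_j\in U_{>0}$. This condition passes to subtuples and is invariant under dihedral permutations \cite[Theorem 1.2]{FG}. A {\em positive curve} is a continuous map $\xi$ from $\R\cup\{\infty\}$ to the flag manifold which sends cyclically ordered tuples to positive tuples.

We say that $\xi$ is {\em normalised} if $\xi(\infty)=F_+$, $\xi(0)=F_-$ and $\xi(1)=vF_-$, where $v\in U$ and $\chi_i(v)=1$ for all $i$. Since $G$ is adjoint, exactly one element of $G$ normalises a given positive curve. For $m\in\sld$, we may then write
$$
\xi\circ m=c(\xi,m)\,(\xi\cdot m),
$$
with $c(\xi,m)\in G$ and $\xi\cdot m$ normalised. This defines a continuous right action on the space of normalised positive curves, equipped with the uniform topology. The map $c$ is continuous, and $c(\xi,mm')=c(\xi,m)c(\xi\cdot m,m')$.

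The curve $\xi$ is {\em quasisymmetric} if $\xi\cdot\sld$ is relatively compact in this space. We identify $\T$ with the set of normalised quasisymmetric curves. A positive curve which is equivariant under a cocompact Fuchsian group has a compact orbit, so it is quasisymmetric.

\subsection{Coordinates}
Let $\xi$ be normalised. For $t\in\R$ write $\xi(t)=u(t)F_-$ with $u(t)\in U$. Then $u(t)^{-1}u(t')\in U_{>0}$ for $t<t'$. The functions $\psi_i=\chi_i\circ u$ are continuous and increasing, and they fix $0$ and $1$.

For an interval $I=[t,t+y]$, we put
$$
z_I=t+iy\in\HH,\qquad \mu_i(I)=\psi_i(t+y)-\psi_i(t),\qquad c_I=u(t)a_I,
$$
where $a_I\in A$ is defined by $\alpha_i(\log a_I)=\log\mu_i(I)$. Let $\Aff$ be the group of maps $m(z)=t+yz$ with $y>0$. For such a map, $c(\xi,m)=c_I$, and the functions attached to $\xi\cdot m$ are $(\psi_i\circ m-\psi_i(t))/\mu_i(I)$.

Recall that $\psi_i$ is {\em $k$-quasisymmetric} if $\mu_i(I)\leq k\mu_i(I')$ whenever $I$ and $I'$ are adjacent and have the same length. Let $\T_k$ be the set of normalised positive curves for which all the $\psi_i$ are $k$-quasisymmetric. For $PGL(n,\R)$, compare the next statement with \cite{RS}.

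\begin{proposition}\label{miura}
The map $\xi\mapsto(\psi_1,\ldots,\psi_l)$ is a bijection from $\T$ onto the set of tuples of normalised quasisymmetric homeomorphisms of $\R$. Each $\T_k$ is compact, and $\T_k\cdot\sld\subset\T_{k'}$ for some $k'$.
\end{proposition}
\proof By (\ref{horizontal}), $u$ is the solution of
\begin{equation}\label{ode}
du=u\sum_ie_i\,d\psi_i,\qquad u(0)=1.
\end{equation}
This solution is a finite sum of iterated Stieltjes integrals. It is therefore determined by the $\psi_i$, and depends continuously on them for locally uniform convergence.

On a compact set of normalised curves, the numbers $-\psi_i(-1)$ are bounded above and away from $0$. Hence a compact $\Aff$-invariant set lies in some $\T_k$.

Conversely, take normalised $k$-quasisymmetric functions $\psi_i$ and solve (\ref{ode}). The increments of $u$ are limits of products of generators. They lie in $U_{\geq0}$ by (P1), and then in $U_{>0}$ by (P2). The tuples $(\psi_i)$ form a compact set, so by (P3) the flags $u(\pm1)F_-$ stay in a compact subset $Z$ of $U^-F_+$. After rescaling, $u(\pm y)F_-\in a_{[0,y]}Z$. As $y\to\infty$, all the $\mu_i([0,y])$ tend to infinity, so these flags converge to $F_+$, uniformly over our compact set. Thus $\xi$ is a positive curve, and $\T_k$ is compact.

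Finally, $\T_k$ is $\Aff$-invariant, so $\T_k\cdot\sld=\T_k\cdot PSO(2)$ is compact and invariant. \qed

We call the topology of uniform convergence {\em weak}. We say that $\xi_j$ converges {\em strongly} to $\xi$ if these curves lie in a common $\T_k$ and the distance from $\xi_j\cdot m$ to $\xi\cdot m$ tends to $0$ uniformly in $m\in\Aff$. Equivalently, each function $\psi_i$ converges in the universal Teichm\"uller space. That space is path connected \cite{A}, so $\T$ is path connected for the strong topology. This is the topology meant in Theorem \ref{mainA}.

\subsection{The standard extension}
The {\em standard extension} of a normalised curve is the continuous map $f=f_\xi$ from $\HH$ to $X$ defined by
$$
f(z_I)=c_I\,o.
$$
For $g\in G$, we put $f_{g\xi}=gf_\xi$. If $J\subset I$, the vector
$$
Y(I,J)=\log a_I-\log a_J
$$
belongs to $\mk a^+$, and it is additive along nested intervals. By (\ref{scale}),
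\begin{equation}\label{step}
c_I^{-1}c_J\in U_1\exp(-Y(I,J)),\qquad d(f(z_I),f(z_J))=|Y(I,J)|+O(1).
\end{equation}
Here the constant depends only on $G$. If $\xi\in\T_k$, there is $C=C(k)$ such that
\begin{equation}\label{holder}
\frac1C\log\frac{|I|}{|J|}-C\ \leq\ \alpha_i(Y(I,J))\ \leq\ C\log\frac{|I|}{|J|}+C.
\end{equation}

\begin{proposition}\label{standard}
Let $\xi\in\T_k$. Then $f_\xi$ is a quasi-isometric embedding, and for $m\in\sld$ the maps $f_{\xi\circ m}$ and $f_\xi\circ m$ are at bounded distance. The constants depend only on $k$. Two quasisymmetric curves whose standard extensions are at finite distance are equal.
\end{proposition}
\proof The cocycle $c$ is bounded on the product of $\T_{k'}$ with any compact subset of $\sld$. This gives $d(f(x),f(x'))\leq C(1+d(x,x'))$. It also shows that $c(\xi,m)o$ is at bounded distance from $f(m(i))$ for every $m\in\sld$, whence the assertion on $f_{\xi\circ m}$.

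For the lower bound on distances, we may therefore assume that the two points lie on a vertical line. It then follows from (\ref{step}) and (\ref{holder}).

As $y\to0$, the point $f(t+iy)$ stays in a Weyl chamber asymptotic to $\xi(t)$, and its distance to each wall tends to infinity. Two such paths at finite distance define the same flag. \qed

We say that a map $h:\HH\to X$ {\em extends} $\xi$ if $d(h,f_\xi)$ is bounded.

\section{Harmonic maps of Hitchin type}\label{type}

\subsection{The Higgs field}
Let $\mk g=\mk k\oplus\mk p$ be the Cartan decomposition. Let $\mk h$, $\mk m$ and $H$ be the complexifications of $\mk k$, $\mk p$ and $K$. Representations of $G^\C$ carry Hermitian norms invariant under $\mk k\oplus i\mk p$, and a star denotes the adjoint.

A smooth map $h:\HH\to X$ has a unique lift $\tilde h$ to $UA$. We write
$$
\tilde h^{-1}d\tilde h=\mathcal A+\Phi\,dz+\Phi^*d\bar z,
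$$
where $\mathcal A$ takes values in $\mk k$ and $\Phi$ in $\mk m$. Replacing $h$ by a translate changes these data by a gauge transformation with values in $K$. We put $\hat\Phi=2y\Phi$, so that $|\hat\Phi|$ is a constant multiple of $|dh|$.

The map $h$ is harmonic when $\Phi$ is holomorphic for $\nabla=d+\mathcal A$. The curvature of $\nabla$ is $-[\Phi,\Phi^*]\,dz\wedge d\bar z$. Hence, for a $\nabla$-holomorphic function $v$ with values in any representation,
\begin{equation}\label{bochner}
\partial_z\partial_{\bar z}|v|^2=|\nabla_zv|^2+|\Phi^*v|^2-|\Phi v|^2.
\end{equation}
Fix homogeneous generators $P_1,\ldots,P_l$ of the invariant polynomials. The {\em differentials of $h$} are $q_j(h)=P_j(\Phi)\,dz^{d_j}$.

\subsection{The Kostant slice}
The following facts are in \cite{K,KR,H}. There are elements $\mathsf x\in i\mk k$ and $\mathsf e,\mathsf f\in\mk m$, spanning a principal subalgebra, with
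$$
[\mathsf x,\mathsf e]=\mathsf e,\qquad \mathsf f=\mathsf e^*,\qquad[\mathsf e,\mathsf f]=2\mathsf x.
$$
The centraliser $\mk z$ of $\mathsf e$ in $\mk g^\C$ lies in $\mk m$. The $P_j$ are coordinates on the slice $\mathcal S=\mathsf f+\mk z$, and for $\lambda\in\C^*$ this slice is preserved by $\lambda\Ad(\lambda^{\mathsf x})$.

For $s\in\mathcal S$, we have $\mk g^\C=[\mk g^\C,s]\oplus\mk z$, and the gradients $\operatorname{grad}P_j(s)$ form a basis of the centraliser of $s$. Since $\dim\mk m=\dim\mk h+l$, the map $\ad s$ is injective on $\mk h$, and
$$
\pi:H\times\mathcal S\to\mk m,\qquad\pi(g,s)=\Ad(g)s,
$$
is a local diffeomorphism.

\subsection{Definition}
A harmonic map is {\em of Hitchin type} if $\Phi$ has a continuous lift $(g,s)$ through $\pi$. In that case $s$ is holomorphic and is determined by the differentials. Differentiating $\Phi=\Ad(g)s$, and using that $\ad s$ is injective on $\mk h$, we get $\mathcal A_{\bar z}=-(\partial_{\bar z}g)g^{-1}$. Thus $g$ is a holomorphic frame in which the Higgs field is $s$. In other words, the Higgs bundle belongs to the Hitchin section.

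The field $\hat\Phi$ then has a lift $(\hat g,\hat s)$, with $\hat g=g\,(2y)^{-\mathsf x}$. Let $\Omega$ be a compact subset of $H\times\mathcal S$, invariant under left multiplication by $K$. We denote by $\mathcal H(\Omega)$ the set of harmonic maps for which $\hat\Phi$ has a continuous lift with values in $\Omega$. A map in some $\mathcal H(\Omega)$ is {\em of bounded Hitchin type}.

\begin{lemma}\label{compact}
The set $\mathcal H(\Omega)$ is invariant under $G$ and $\Aff$. Its elements are uniformly Lipschitz. Those with $h(i)=o$ form a compact set for smooth convergence on compact sets.
\end{lemma}
\proof The first two assertions follow from the definition. Uniformly Lipschitz harmonic maps with $h(i)=o$ have smoothly convergent subsequences. Since $\pi$ is a local diffeomorphism and $\Omega$ is compact, the lifts are equicontinuous and pass to the limit. \qed

\section{Statement of the main results}\label{state}

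Let $\Q_C$ be the closed ball of radius $C$ in $\Q$. It is compact for locally uniform convergence, which we again call the weak topology. Here is the precise form of Theorem \ref{mainA}.

\begin{theorem}\label{main}
Every $\xi\in\T$ is extended by a unique harmonic map $h_\xi$. Moreover,
\begin{itemize}
\item[(i)] the maps $h_\xi$ and their translates are exactly the harmonic maps of bounded Hitchin type, which are therefore quasi-isometric embeddings;
\item[(ii)] the map $\mathbf q:\xi\mapsto q(h_\xi)$ is a $\sld$-equivariant bijection from $\T$ onto $\Q$;
\item[(iii)] $\mathbf q$ sends each $\T_k$ into some $\Q_C$, its inverse sends each $\Q_C$ into some $\T_k$, and both are weakly continuous on these sets;
\item[(iv)] $\mathbf q$ is a homeomorphism from the strong topology to the norm topology.
\end{itemize}
\end{theorem}

The proof rests on a coarse statement in which harmonicity does not appear. Fix an integer $N\geq2$. The {\em children} of an interval are the $N$ pieces obtained by cutting it into equal parts. A map $h:\HH\to X$ is {\em $N$-escaping} if, for every interval $I$ and every $p\in X$,
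\begin{equation}\label{escaping}
\frac1N\sum_{J\ \mathrm{child\ of}\ I}d(p,h(z_J))\ \geq\ d(p,h(z_I))+1.
\end{equation}
This is a discrete variant of the stability of \cite{RS}.

\begin{theorem}\label{estimate}
For all $L$ and $N$, there exist $R_0$ and $k$ with the following property. If an $L$-Lipschitz $N$-escaping map $h$ extends a normalised positive curve $\xi$, then $d(h,f_\xi)\leq R_0$ and $\xi\in\T_k$.
\end{theorem}

\section{Passing a flag}\label{past}

In this section $\xi$ is any normalised positive curve. The constants written $O(1)$ depend only on $G$.

\subsection{Definition and first consequences}
The compact set $U_1$ fixes $F_+$. We can therefore fix an open neighbourhood $W$ of $F_+$ such that $U_1^{-1}W$ is relatively compact in $U^-F_+$. We say that an interval $I$ is {\em past} a flag $F$ if it is contained in an interval $I'$ such that $c_{I'}^{-1}F\in W$. Every subinterval of $I$ is then past $F$.

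For a unit vector $Z\in\mk a^+$ and a flag $F=gF_+$, let $b_{F,Z}$ be a Busemann function of the ray $g\exp(tZ)o$. Every Busemann function has this form. For $x,p\in X$, let $\delta(x,p)\in\mk a^+$ be the vector such that $(x,p)$ is a translate of $(o,\exp(\delta(x,p))o)$. Recall that
\begin{equation}\label{kostant}
b_{F,Z}(x)-b_{F,Z}(p)\leq\langle Z,\delta(x,p)\rangle.
\end{equation}

\begin{lemma}\label{away}
Let $J\subset I$ be intervals.
\begin{itemize}
\item[(i)] If $I$ is past $F$, then
$$
b_{F,Z}(f(z_J))-b_{F,Z}(f(z_I))=\langle Z,Y(I,J)\rangle+O(1).
$$
\item[(ii)] To each $p\in X$ one can attach a finite set $\mathcal E_p$ of flags, whose cardinality depends only on $G$, such that if $I$ is past all the flags of $\mathcal E_p$, then
$$
d(p,f(z_J))\geq\Big(d(p,f(z_I))^2+d(f(z_I),f(z_J))^2\Big)^{1/2}-O(1).
$$
\end{itemize}
\end{lemma}
\proof Let $Y\in\mk a^+$. Conjugation by $\exp Y$ keeps a compact subset of $U^-$ bounded, uniformly in $Y$. Hence, for $F\in U_1^{-1}W$,
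\begin{equation}\label{buse}
b_{F,Z}(\exp(-Y)o)-b_{F,Z}(o)=\langle Z,Y\rangle+O(1).
\end{equation}
With (\ref{step}), this gives (i) for the pairs $(I',I)$ and $(I',J)$. We obtain (i) by subtraction.

By compactness, there is a finite set $\mathcal E_o$ of flags which meets $\kappa W$ for every $\kappa\in K$. Choose $g$ with $p=go$, and put $\mathcal E_p=g\mathcal E_o$. Every point $x$ can be written $g\kappa\exp(-\delta(x,p))o$. So (\ref{kostant}) and (\ref{buse}) give
$$
\langle Z,\delta(x,p)\rangle=\max_{F\in\mathcal E_p}\big(b_{F,Z}(x)-b_{F,Z}(p)\big)+O(1).
$$
Apply (i) to each $F\in\mathcal E_p$. Since $\mk a^+$ spans $\mk a$, we get
$$
\delta(f(z_J),p)=\delta(f(z_I),p)+Y(I,J)+O(1).
$$
Two vectors of $\mk a^+$ have a nonnegative scalar product, and (ii) follows. \qed

\subsection{Most intervals are past a given flag}
Starting from an interval $I_0$, we get a random sequence $I_0\supset I_1\supset\cdots$ by choosing at each step one of the $N$ children uniformly. We write $\Vert Y\Vert=\sum_i\alpha_i(Y)$ for $Y\in\mk a^+$.

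\begin{proposition}\label{absorb}
For all $N$, $\Lambda$ and $\epsilon>0$, there exists $n_0$ with the following property. Let $n\geq n_0$, and assume that every descendant $J$ of $I_0$, of any generation $j$, satisfies
$$
\Vert Y(I_0,J)\Vert\leq\Lambda\max(n,j).
$$
Then, for every flag $F$, the probability that $I_n$ is not past $F$ is at most $\epsilon$.
\end{proposition}

The hypothesis allows a single step of size comparable to $n$. It thus gives no bound on the quasisymmetry constant which is independent of $n$. This will be essential in Section \ref{core}.

We measure the distortion below an interval by
$$
\Theta(I)=\sum_{p\geq1}2^{-p}\avg_J\Vert Y(I,J)\Vert,
$$
where the average is over the descendants of $I$ of generation $p$.

\begin{lemma}\label{chance}
For every $M$, there exists $p=p(M,N)$ such that, if $\Theta(I)\leq M$ and $F$ is any flag, some descendant of $I$ of generation $p$ is past $F$.
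\end{lemma}
\proof Suppose not. After rescaling, we get curves $\xi_j$ with $\Theta([0,1])\leq M$, and flags $F_j$, such that no descendant of $[0,1]$ of generation $j$ is past $F_j$. We may assume that $F_j$ converges to a flag $F$.

On $[0,1]$, the maps $u_j$ take values in $U_1$, and by (\ref{horizontal}) they have uniformly bounded variation. By Helly's theorem, a subsequence converges pointwise to a map $u$. Its increments lie in $U_{\geq0}$. The bound on $\Theta$ gives, for each descendant $J$, a positive lower bound on $\mu_i(J)$ independent of $j$. So the functions $\chi_i\circ u$ are strictly increasing, although they may have jumps.

By Lemma \ref{transverse}, there is a point of continuity $t_0$ of $u$ such that $u(t_0)^{-1}F\in U^-F_+$. Let $J=[t,t']$ be a descendant containing $t_0$, and define $c_J$ using $u$. When $J$ shrinks to $t_0$, the element $u(t)$ tends to $u(t_0)$ and all the $\mu_i(J)$ tend to $0$. Hence $c_J^{-1}F=a_J^{-1}u(t)^{-1}F$ tends to $F_+$.

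Fix $J$ such that $c_J^{-1}F\in W$. By pointwise convergence, $J$ is past $F_j$ for the curve $\xi_j$ when $j$ is large. So are its descendants, which is a contradiction. \qed

\noindent{\sc Proof of Proposition \ref{absorb}:} The sequence $y_j=\EE\Vert Y(I_0,I_j)\Vert$ is nondecreasing. By additivity,
$$
\sum_{j<n}\EE\,\Theta(I_j)=\sum_{p\geq1}2^{-p}\sum_{j<n}(y_{j+p}-y_j)\leq\sum_{p\geq1}2^{-p}p\,\Lambda(n+p)\leq8\Lambda n.
$$
Put $M=16\Lambda/\epsilon$, and let $p$ be given by Lemma \ref{chance}. Let $\omega_j$ be the probability that $I_j$ is not past $F$. This sequence is nonincreasing, and
$$
\omega_j-\omega_{j+p}\geq N^{-p}\big(\omega_j-\mathbb P(\Theta(I_j)>M)\big).
$$
We sum over $j<n$ and use Markov's inequality. This gives
$$
p\geq N^{-p}(n\omega_n-n\epsilon/2).
$$
So $\omega_n\leq\epsilon$ as soon as $n\geq2pN^p/\epsilon$. \qed

\begin{coro}\label{drift}
For every $k$, there exist $c>0$ and $r_0$ such that, for $\xi\in\T_k$, for every Busemann function $b$, and for every circle $S(x,r)$ in $\HH$ with $r\geq r_0$,
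$$
\avg_{S(x,r)}\,b\circ f\geq b(f(x))+cr.
$$
\end{coro}
\proof We may assume $x=i$. Write $b=b_{F,Z}$. Given $\epsilon>0$, choose an interval $I_0$ of visual measure at least $1-\epsilon$, and take $N=2$. By (\ref{holder}) and Proposition \ref{absorb}, there is $n=n(k,\epsilon)$ such that the descendants of generation $n$ which are past $F$ cover a set of visual measure at least $1-2\epsilon$.

Let $t$ be in this set. For large $r$, the point at distance $r$ on the ray from $i$ to $t$ is within $C(\epsilon)$ of $z_J$, where $J$ is a descendant containing $t$ of length comparable to $e^{-r}$. By Lemma \ref{away}(i) and (\ref{holder}), the function $b\circ f-b(f(i))$ is at least $c_1r-C(k,\epsilon)$ there. In all other directions it is at least $-C_1(1+r)$. The positive constants $c_1$ and $C_1$ depend only on $k$, so it suffices to take $\epsilon$ small. \qed

\section{Harmonic extensions}\label{ext}

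We recall a fact about a Busemann function $b$ with unit gradient $V$. Its Hessian is the square root of $(\ad V)^2$, acting on the tangent space. So if $h$ is harmonic, $b\circ h$ is subharmonic. It is harmonic exactly when $V$ commutes with the image of $dh$, and $V$ is then parallel along $h$.

Conversely, a parallel unit field along $h$ which commutes with $dh$ is a flat section of the adjoint bundle. It is thus tangent to a family of parallel geodesics, and is the gradient of a Busemann function.

\begin{proposition}\label{extension}
Every $\xi\in\T_k$ is extended by a unique harmonic map $h_\xi$. Both $d(h_\xi,f_\xi)$ and $|dh_\xi|$ are bounded in terms of $k$. The map $\xi\mapsto h_\xi$ is continuous on $\T_k$ for smooth convergence on compact sets, and $h_\xi\circ m=c(\xi,m)h_{\xi\cdot m}$.
\end{proposition}
\proof We follow the strategy of \cite{BH2} and \cite{RS}. All constants depend only on $k$. Choose $L$ with $d(f(x),f(x'))\leq L(1+d(x,x'))$, and assume $cr_0\geq1$ in Corollary \ref{drift}. Let $B$ be a large disc, and $h$ the harmonic map on $B$ which agrees with $f$ on $\partial B$. Let $R$ be the maximum of $d(h,f)$, attained at $x_0$. Put $h_0=h(x_0)$ and $f_0=f(x_0)$. We first bound $R$.

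{\em Near the boundary.} Assume $d(x_0,\partial B)\leq r_0+2$. The function $d(h,f_0)$ is subharmonic, so $R$ is at most the mean of $L(1+d(x_0,\cdot))$ for the harmonic measure of $\partial B$ seen from $x_0$. Use the disc model with the same centre as $B$. Let $\eta$ be the Euclidean distance from $x_0$ to $\partial B$, and $\vartheta$ the angle measured from $x_0$. The Poisson kernel is at most $C\eta/(\eta^2+\vartheta^2)$, and the hyperbolic distance is at most $C+2\log(1+|\vartheta|/\eta)$. So the mean is bounded.

{\em In the interior.} Otherwise, let $r\in\{r_0,r_0+1\}$. For $x\in S(x_0,r)$, Reshetnyak's quadruple inequality gives
$$
d(h(x),f_0)^2+d(h_0,f(x))^2\leq2R^2+2\,d(h(x),h_0)\,d(f(x),f_0).
$$
The function $d(h_0,\cdot)$ is bounded below by a Busemann function which agrees with it at $f_0$. By Corollary \ref{drift}, the average of $d(h_0,f)$ on the circle is at least $R+1$. Therefore
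\begin{equation}\label{two}
\Big(\avg_{S(x_0,r)}d(h,f_0)^2-R^2\Big)+2R\ \leq\ 2L(1+r)\avg_{S(x_0,r)}d(h,h_0).
\end{equation}
We have $\Delta\,d(h,f_0)^2\geq2|dh|^2$. By Green's formula, the term in parentheses is nonnegative and controls the energy of $h$ on $B(x_0,r-1/2)$.

Take first $r=r_0+1$. Since $d(h,h_0)\leq2R+L(1+r)$ on the circle, this energy is at most $C(1+R)$. Bochner's inequality $\Delta|dh|^2\geq-2|dh|^2$ and the mean value inequality give $|dh|\leq C\sqrt{1+R}$ on $B(x_0,r_0)$. Now (\ref{two}) with $r=r_0$ gives $R\leq C\sqrt{1+R}$. So $R$ is bounded.

By Cheng's gradient estimate \cite{C}, $|dh|$ is bounded at distance at least $1$ from $\partial B$. Letting $B$ exhaust $\HH$, we obtain a harmonic extension with the required bounds.

{\em Uniqueness.} Let $h$ and $h'$ be two harmonic extensions. They are Lipschitz by \cite{C}. Take points where $d(h,h')$ approaches its supremum, move them to $i$ by $\Aff$, renormalise, and pass to a limit. We get two harmonic extensions of some curve of $\T_k$, whose distance attains the same supremum. Being subharmonic, this distance is constant.

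If it is not zero, the unit field pointing from the first map to the second is parallel and commutes with the differential, by the equality case of the second variation formula \cite{SY}. Some Busemann function is then harmonic along the first map. This contradicts Corollary \ref{drift} for large $r$. So $h=h'$.

Continuity and equivariance follow from uniqueness, the uniform bounds and Proposition \ref{standard}. \qed

\section{Bounded differentials}\label{bounded}

\subsection{An estimate on closed surfaces}
The harmonic maps of Theorem \ref{hitchin} are of Hitchin type by construction. The lower bound in the next proof is, for $PGL(n,\R)$, the domination inequality of Q. Li \cite{Li}.

\begin{proposition}\label{apriori}
For every $C$, there is a compact set $\Omega_C$ with the following property. If $q\in\Q_C$ is invariant under a cocompact torsion free Fuchsian group, the harmonic map given by Theorem \ref{hitchin} belongs to $\mathcal H(\Omega_C)$.
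\end{proposition}
\proof Simpson's estimate states that a bound on the eigenvalues of the Higgs field of a harmonic bundle on a disc gives a bound on its norm on any smaller disc (\cite{S2}, \cite[Section 2]{Mo}). So $|\hat\Phi|$ is bounded in terms of $C$.

Let $\mk b\subset\mk g^\C$ be the Borel subalgebra on which $\ad\mathsf x\geq0$. Let $\mathsf N$ be the corresponding unipotent group, and $\beta_1,\ldots,\beta_l$ the simple roots. Decompose $\mathsf f=\sum\sqrt{\nu_i}\,\mathsf f_i$ into root vectors with $[\mathsf f_i^*,\mathsf f_i]=\beta_i^\vee$. Then $\nu_i>0$ and $\sum\nu_i\beta_i^\vee=2\mathsf x$. The Iwasawa decomposition of $G^\C$ gives
$$
\hat g=\kappa\exp(-w/2)\,\mathsf n,\qquad w=\sum_iw_i\beta_i^\vee,
$$
with $\kappa$ unitary, $w_i$ real and $\mathsf n\in\mathsf N$. Hitchin's bundle is induced from the canonical bundle by the cocharacter $\mathsf x$, so the functions $w_i$ descend to the closed surface. We have
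\begin{equation}\label{frame}
\Ad(\kappa^{-1})\hat\Phi\ \in\ \sum_i\sqrt{\nu_i}\,e^{\beta_i(w)/2}\,\mathsf f_i+\mk b.
\end{equation}
In particular the $\beta_i(w)$ are bounded above.

Let $v_0$ be a unit highest weight vector whose weight is $p$ times the $i$-th fundamental weight, for some $p>0$. The function $v=gv_0$ is holomorphic, and $|v|^2=e^{-pw_i}(2y)^{p\nu_i}$. The components of $\hat\Phi v$ and $\hat\Phi^*v$ along $v$ have the same norm. By (\ref{frame}), the rest of $\hat\Phi v$ has square norm $p\nu_ie^{\beta_i(w)}|v|^2$. Hence (\ref{bochner}) and the Cauchy--Schwarz inequality give
$$
\Delta\log|v|^2\geq-p\nu_ie^{\beta_i(w)},
$$
where $\Delta=4y^2\partial_z\partial_{\bar z}$. Since $\Delta\log y=-1$, this reads
$$
\Delta w_i\leq\nu_i\big(e^{\beta_i(w)}-1\big).
$$

Let $a$ be the minimum of $w_i/\nu_i$ over all indices and all points. Where it is attained, we get $\beta_i(w)\geq0$. Since $\beta_i(\beta_j^\vee)\leq0$ for $j\neq i$, we also have $\beta_i(w)\leq a\,\beta_i(2\mathsf x)=2a$ there. Thus
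\begin{equation}\label{domination}
w_i\geq0\quad\hbox{everywhere, for all } i.
\end{equation}

Each $w_i$ is a combination of the $\beta_j(w)$ with positive coefficients. Together with the upper bounds, this shows that $w$ is bounded. Then $\Ad(\mathsf n)\hat s$ is bounded. The map $\mathsf N\times\mathcal S\to\mathsf f+\mk b$ is an isomorphism of varieties \cite{K}, so $\mathsf n$ and $\hat s$ are bounded. \qed

\subsection{Uniqueness}
\begin{proposition}\label{unique}
Two harmonic maps of bounded Hitchin type with the same differentials differ by an element of $G$.
\end{proposition}
\proof Let $(g,s)$ and $(g',s)$ be the lifts. We work in the adjoint representation. The endomorphism $T=g'g^{-1}=\hat g'\hat g^{-1}$ is bounded, as is its inverse. It is holomorphic from $\nabla$ to $\nabla'$, and $T\Phi=\Phi'T$. By (\ref{bochner}),
$$
\Delta|T|^2=4y^2|\nabla_zT|^2+|\hat\Phi'^*T-T\hat\Phi^*|^2.
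$$

By the Omori--Yau maximum principle, there are points along which $|T|$ tends to its supremum and the right hand side tends to $0$. Take limits of $T$, $\hat\Phi$ and $\hat\Phi'$ along these points. The limit $T_\infty$ intertwines both the fields and their adjoints. So $\log(T_\infty^*T_\infty)$ is an element of $\mk h$ which commutes with a point of the image of $\pi$. It is therefore zero.

Thus $\sup|T|^2=\dim G$. Since $|\det T|=1$, it follows that $T$ takes values in $K$. The formula then shows that $T$ is parallel. So $T$ is a gauge transformation with values in $K$ between the two Maurer--Cartan forms. \qed

\subsection{The drift}
\begin{proposition}\label{escape}
For every $\Omega$, there exists $N$ such that all maps in $\mathcal H(\Omega)$ are $N$-escaping.
\end{proposition}
\proof Let $h\in\mathcal H(\Omega)$, with Lipschitz constant at most $L=L(\Omega)$. Let $b$ be a Busemann function, and put $\varphi=b\circ h$.

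{\em First step: $\varphi$ is not harmonic on any open set.} Otherwise it is harmonic everywhere, by analyticity. The gradient $V$ of $b$ is then parallel along $h$ and commutes with $\Phi$. Hence
$$
V=\sum_jp_j\operatorname{grad}P_j(\Phi)=\sum_jp_j\,(2y)^{1-d_j}\operatorname{grad}P_j(\hat\Phi),
$$
where the $p_j$ are holomorphic functions. The vectors $\operatorname{grad}P_j(\hat\Phi)$ are uniformly independent, since $\hat\Phi$ stays in $\pi(\Omega)$. So $p_j=O(y^{d_j-1})$. As $d_j\geq2$, the function $p_j$ extends continuously by zero to the real line. It thus vanishes, which contradicts $|V|=1$.

By Lemma \ref{compact} and the compactness of the visual boundary of $X$, the integral of $\Delta\varphi$ over any disc of radius $1/10$ is therefore bounded below by a positive constant depending only on $\Omega$.

{\em Second step.} By $\Aff$-invariance we may take $I=[0,1]$. Put
$$
\bar\varphi(\tau)=\int_0^1\varphi(t+ie^{-\tau})\,dt.
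$$
With $y=e^{-\tau}$, we have $\Delta=y^2\partial_t^2+\partial_\tau^2+\partial_\tau$. Moreover $|\partial_t\varphi|\leq L/y$ and $|\partial_\tau\varphi|\leq L$. Integrating, we find
$$
\bar\varphi(\tau_0)-\bar\varphi(0)\geq\int_0^{\tau_0}\!\!\int_0^1\Delta\varphi\,dt\,d\tau-3L.
$$

The measure $dt\,d\tau$ is $y$ times the hyperbolic area. The region $0\leq t\leq 1$, $j\leq\tau\leq j+1$ contains a number of disjoint discs of radius $1/10$ comparable to $e^j$. By the first step, the integral is at least $c(\tau_0-1)$, with $c=c(\Omega)>0$.

Take $\tau_0=\log N$. For any interval $J$ and $t\in J$, the point $t+i|J|$ is within distance $1$ of $z_J$. Hence, if $N$ is large,
$$
\frac1N\sum_{J\ \mathrm{child\ of}\ I}\varphi(z_J)\geq\varphi(z_I)+c(\log N-1)-5L\geq\varphi(z_I)+1.
$$
Finally, $d(p,\cdot)$ is bounded below by a Busemann function which agrees with it at $h(z_I)$. This gives (\ref{escaping}). \qed

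\section{The main estimate}\label{core}

We now prove Theorem \ref{estimate}. Let $f=f_\xi$, and
$$
D(I)=d(h(z_I),f(z_I)),\qquad R=\sup_ID(I)<\infty.
$$
The letter $C$ denotes constants depending only on $G$, $L$ and $N$. We fix $\epsilon\in(0,1)$, to be chosen at the end. We assume that $R$ is large in terms of $G$, $L$, $N$ and $\epsilon$, and look for a contradiction. Put
$$
n=\lceil\epsilon R\rceil,\qquad m=\lceil\epsilon^2R\rceil.
$$

The idea is as follows. After a delay of $m$ generations, $f$ moves away from $h$ by positivity, while $h$ moves away from $f$ by hypothesis. Their distance cannot exceed $R$, so it must be small on average. Positivity then spreads this bound to every interval.

\subsection{Growth of the mean square distance}
Let $I_0$ be any interval, and $(I_j)$ the random sequence of its descendants. Write $h_j=h(z_{I_j})$, $f_j=f(z_{I_j})$ and $D_j=D(I_j)$. Since $h$ is Lipschitz,
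\begin{equation}\label{speed}
d(h_j,h_{j+p})\leq Cp,\qquad d(f_j,f_{j+p})\leq2R+Cp.
\end{equation}

\begin{lemma}\label{growth}
For every $j\geq m$,
$$
\EE\,D_{j+n}^2\geq(1+2\epsilon)\,\EE\,D_j^2-C\epsilon^2R^2.
$$
\end{lemma}
\proof We condition on $I_{j-m}$, and put $p=h_{j-m}$. By (\ref{step}) and (\ref{speed}), the hypothesis of Proposition \ref{absorb} holds for the interval $I_{j-m}$ and the integer $m$, with $\Lambda=C/\epsilon^2$. This value does not depend on $R$. So, for large $R$, the interval $I_j$ is past all the flags of $\mathcal E_p$ with probability at least $1-\epsilon^2$.

Assume that this event occurs. All the distances below are at most $CR$, so Lemma \ref{away}(ii) gives
$$
d(p,f_{j+n})^2\geq d(p,f_j)^2+d(f_j,f_{j+n})^2-CR.
$$
Since $d(p,h_j)\leq C\epsilon^2R$, we deduce
$$
d(h_j,f_{j+n})^2\geq D_j^2+d(f_j,f_{j+n})^2-C\epsilon^2R^2.
$$

In the nonpositively curved space $X$, the squares of the diagonals of a quadrilateral add up to at most the sum of the squares of the sides:
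$$
d(h_{j+n},f_j)^2+d(h_j,f_{j+n})^2\leq D_j^2+D_{j+n}^2+d(h_j,h_{j+n})^2+d(f_j,f_{j+n})^2.
$$
We combine the last two inequalities. The displacement of $f$, on which we have no good bound, cancels. Since $d(h_j,h_{j+n})\leq C\epsilon R$, there remains
$$
D_{j+n}^2\geq d(h_{j+n},f_j)^2-C\epsilon^2R^2.
$$

Outside our event, the same inequality holds with the error $CR^2$. Hence
$$
\EE\,D_{j+n}^2\geq\EE\,d(h_{j+n},f_j)^2-C\epsilon^2R^2.
$$

We now condition on $I_j$, and apply (\ref{escaping}) $n$ times with the fixed point $f_j$. The conditional expectation of $d(h_{j+n},f_j)$ is at least $D_j+n$. That of its square is therefore at least $D_j^2+2nD_j$. Since $n\geq\epsilon R\geq\epsilon D_j$, the lemma follows. \qed

\begin{coro}\label{good}
Every interval $I$ contains an interval $J$ such that
$$
d(h(z_I),f(z_J))\leq C\sqrt\epsilon\,R.
$$
\end{coro}
\proof Take $I_0=I$. Let $x_j=R^{-2}\,\EE\,D_j^2-C\epsilon/2$, with the constant of Lemma \ref{growth}. The lemma says that $x_{j+n}\geq(1+2\epsilon)x_j$ for $j\geq m$. Since $x_j\leq1$ for all $j$, we must have $x_m\leq0$. So some descendant $J$ of generation $m$ satisfies $D(J)\leq C\sqrt\epsilon R$. Moreover $d(h(z_I),h(z_J))\leq Cm$. \qed

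\subsection{Proof of Theorem \ref{estimate}}
Let $I$ be any interval. Let $I^-$ and $I^+$ be its left and right neighbours of the same length. Choose $J^-\subset I^-$, $J\subset I$ and $J^+\subset I^+$ by Corollary \ref{good}. The three points $c_{J^-}o$, $c_Jo$ and $c_{J^+}o$ are within $C\sqrt\epsilon R$ of $h(z_I)$.

For $v\in U$ and $a\in A$, both $|\log a|$ and $\log(1+|\chi_i(v)|)$ are at most $C(1+d(o,va\,o))$. We apply this to $c_{J^-}^{-1}c_J$ and to $c_{J^-}^{-1}c_{J^+}$. Let $\hat I$ be the interval between the left endpoints of $J^-$ and $J^+$. We get
$$
\frac{\mu_i(J^-)}{\mu_i(J)}\leq e^{C\sqrt\epsilon R},\qquad\frac{\mu_i(\hat I)}{\mu_i(J^-)}\leq e^{C\sqrt\epsilon R}.
$$

Since $J\subset I\subset\hat I$, it follows that $|Y(I,J)|\leq C\sqrt\epsilon R$. By (\ref{step}) and Corollary \ref{good}, we get $D(I)\leq C\sqrt\epsilon R$. As $I$ is arbitrary, $R\leq C\sqrt\epsilon R$. Choosing $\epsilon$ with $C\sqrt\epsilon<1$ gives the contradiction. Hence $R\leq R_0(G,L,N)$.

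Finally, let $I$ and $I'$ be adjacent intervals of the same length. Then $d(c_Io,c_{I'}o)\leq2R_0+L$. This bounds the ratios $\mu_i(I)/\mu_i(I')$, so $\xi$ lies in some $\T_k$ with $k=k(G,L,N)$. \qed

\section{Proofs of the main results}\label{end}

\subsection{Proof of Theorem \ref{main}}
By Proposition \ref{extension}, the map $\mathbf q$ is well defined and equivariant. It sends each $\T_k$ weakly continuously into some $\Q_C$.

\subsubsection{From differentials to curves}
Let $q\in\Q_C$. By Lemma \ref{poincare}, $q$ is a weak limit of elements $q^j\in\Q_{C+1}$ invariant under cocompact torsion free groups. Let $h^j$ and $\xi^j$ be given by Theorems \ref{hitchin} and \ref{lfg}, translated so that $\xi^j$ is normalised.

The curve $\xi^j$ is quasisymmetric. By Proposition \ref{standard}, its standard extension is equivariant up to a bounded error. By cocompactness, $h^j$ extends $\xi^j$, so $h^j=h_{\xi^j}$. So far the constants depend on $j$.

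By Proposition \ref{apriori}, all the $h^j$ belong to $\mathcal H(\Omega_{C+1})$. By Proposition \ref{escape}, they are $L$-Lipschitz and $N$-escaping, with $L$ and $N$ depending only on $C$. Theorem \ref{estimate} now shows that all the $\xi^j$ lie in one $\T_k$, with $k$ depending only on $C$. A subsequence converges to some $\xi\in\T_k$. By Proposition \ref{extension} and Lemma \ref{compact},
$$
\mathbf q(\xi)=q\qquad\hbox{and}\qquad h_\xi\in\mathcal H(\Omega_{C+1}).
$$

Thus $\mathbf q$ is onto. By Proposition \ref{unique}, we have also proved the following.
\begin{itemize}
\item[$(*)$] A harmonic map of bounded Hitchin type with differentials in $\Q_C$ belongs to $\mathcal H(\Omega_{C+1})$, and is a translate of some $h_\xi$ with $\xi\in\T_{k(C)}$.
\end{itemize}

\subsubsection{Every extension is of bounded Hitchin type}
Let $\T'$ be the set of those $\xi\in\T$ for which $h_\xi$ is of bounded Hitchin type. It is not empty. Let $(\xi_t)_{t\in[0,1]}$ be a strongly continuous path. It lies in some $\T_k$. We show that the set of $t$ with $\xi_t\in\T'$ is closed and open.

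The differentials $\mathbf q(\xi_t)$ lie in a fixed $\Q_C$. So closedness follows from $(*)$, Lemma \ref{compact} and the continuity of $\xi\mapsto h_\xi$.

For openness, let $\hat\Phi_\xi$ be the field of $h_\xi$. For $m\in\Aff$, the element $c(\xi,m)$ belongs to $UA$, hence
$$
\hat\Phi_\xi(m(i))=\hat\Phi_{\xi\cdot m}(i).
$$
The map $\xi\mapsto\hat\Phi_\xi(i)$ is uniformly continuous on the compact set $\T_k$. So $t\mapsto\hat\Phi_{\xi_t}$ is continuous for the sup norm on $\HH$.

Now let $\Omega$ be compact. For $\omega\in\Omega$, the local inverse of $\pi$ at $\omega$ is defined on a ball of uniform radius around $\pi(\omega)$. It depends continuously on $\omega$, and takes values in a fixed compact set. Therefore a continuous map to $\mk m$ which is uniformly close to one with a lift in $\Omega$ also has a relatively compact continuous lift. This proves openness.

Since $\T$ is path connected, $\T'=\T$. With $(*)$ and Proposition \ref{standard}, this gives (i).

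\subsubsection{Conclusion}
Assume $\mathbf q(\xi)=\mathbf q(\xi')$. By (i) and Proposition \ref{unique}, $h_{\xi'}=gh_\xi$ for some $g\in G$. By Proposition \ref{standard}, $\xi'=g\xi$. Both curves are normalised, so $\xi'=\xi$. This proves (ii).

The first paragraph now shows that $\mathbf q^{-1}(\Q_C)\subset\T_{k(C)}$. On this compact set $\mathbf q$ is continuous and injective, so (iii) follows.

A bounded sequence $q^j$ converges to $q$ in norm exactly when the weak distance from $m^*q^j$ to $m^*q$ tends to $0$ uniformly in $m\in\Aff$. Strong convergence in $\T$ was defined in the same way. The maps $\mathbf q$ and $\mathbf q^{-1}$ are equivariant, and uniformly continuous on the compact sets $\T_k$ and $\Q_C$. This proves (iv). \qed

\subsection{Proof of Theorem \ref{mainB}}
A curve $\xi\in\T$ is equivariant exactly when it is fixed by $\Gamma$, and then $\rho(\gamma)=c(\xi,\gamma)$. So the parametrisation follows from Theorem \ref{main}(ii). The map $h_\xi$ is an equivariant quasi-isometric embedding, so $\rho$ is discrete. Since $\xi$ is injective, $\rho$ is faithful.

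If $\gamma$ is hyperbolic, we may conjugate it to $z\mapsto e^\ell z$, which does not change $\Vert q\Vert$. Then $\rho(\gamma)^j=a_{[0,e^{j\ell}]}$. We apply (\ref{holder}) to $[0,1]\subset[0,e^{j\ell}]$, with the constant $k$ of Theorem \ref{main}(iii), and let $j$ tend to infinity. \qed

\subsection{Proof of Theorem \ref{mainC}}
For $\xi\in\T$, apply Lemma \ref{poincare} to $\mathbf q(\xi)$ and use Theorem \ref{main}(iii).

For a general positive curve, approximate the $\psi_i$ locally uniformly by normalised bi-Lipschitz homeomorphisms. By Proposition \ref{miura} and (\ref{ode}), we get curves in $\T$ which converge to $\xi$ locally uniformly on $\R$, and agree with it at $\infty$.

To see that the convergence is uniform near $\infty$, reparametrise by $z\mapsto-1/z$. The normalising elements converge. The new functions $\psi_i$ converge pointwise to continuous limits, hence locally uniformly since they are monotone. By (\ref{ode}), so do the curves. \qed

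\subsection{Proof of Theorem \ref{mainD}}
By Theorem \ref{mainB} we may assume that $S=\HH/\Gamma$ is not compact. Exhaust it by relatively compact, connected, $\pi_1$-injective open subsurfaces $S_j$. Their universal covers may be taken to be domains exhausting $\HH$. The hyperbolic metric of $S_j$ is larger than that of $S$, so the differentials are bounded on $S_j$.

Theorem \ref{mainB} gives harmonic maps $h^j$ of Hitchin type on these domains, with discrete and faithful holonomies $\rho_j$. We normalise them by $h^j(i)=o$.

Inequality (\ref{domination}) passes to the limit in the construction of $h^j$, so it holds relative to the metric of $S_j$. Decreasing the metric increases the $w_i$, so it also holds relative to the metric of $S$. Simpson's estimate bounds the Higgs fields on compact sets. As in Proposition \ref{apriori}, the lifts are then bounded on compact sets.

So a subsequence converges to a harmonic map of Hitchin type with the given differentials. Since $\rho_j(\gamma)o=h^j(\gamma(i))$, we may assume that $\rho_j$ converges pointwise to its holonomy $\rho$.

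The end of the argument is classical. Fix non commuting elements $a,b\in\Gamma$. If $\rho$ is not discrete and faithful, there is $\gamma\neq1$ such that $\rho$ sends $\gamma$, $a\gamma a^{-1}$ and $b\gamma b^{-1}$ into an open Zassenhaus neighbourhood. So does $\rho_j$ for large $j$. These three elements therefore generate a nilpotent, hence cyclic, subgroup of the free group $\Gamma$. Then $a$ and $b$ lie in the maximal cyclic subgroup containing $\gamma$, which is a contradiction. \qed

\section{Appendix: two lemmas}\label{app}

The first lemma allows jumps, because the limits in Lemma \ref{chance} need not be continuous.

\begin{lemma}\label{transverse}
Let $u:[0,1]\to U$ satisfy $u(t)^{-1}u(t')\in U_{\geq0}$ for $t<t'$. Assume that all the $\chi_i\circ u$ are strictly increasing. Then, for every flag $F$, there is a point of continuity $t_0\in(0,1)$ of $u$ such that $u(t_0)^{-1}F\in U^-F_+$.
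\end{lemma}
\proof By (\ref{horizontal}), $u$ is continuous outside a countable set. Let $B^-$ be the stabiliser of $F_-$, with Lie algebra $\mk b^-$. Its orbits on the flag manifold are the Bruhat cells, and $U^-F_+$ is the open one. Choose a point of continuity $t_0\in(0,1)$ for which the cell $\mathcal C$ containing $F_0=u(t_0)^{-1}F$ has the largest dimension. Suppose that $\mathcal C$ is not open.

We view the $e_i$ as vector fields. For $b\in B^-$, we have $\Ad(b)e_i\in\R^*e_i+\mk b^-$. So if $e_i$ is tangent to $\mathcal C$ at one point, it is tangent everywhere. Let $\theta$ be the set of these indices. Since $\mk b^-$ and the $e_i$ generate $\mk g$, some index is not in $\theta$.

At the point of $\mathcal C$ fixed by $A$, the $e_i$ with $i\notin\theta$ define nonzero normal vectors with distinct weights. They are thus linearly independent modulo the tangent space of $\mathcal C$. By $B^-$-equivariance, the same holds at $F_0$.

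Let $t>t_0$ be a point of continuity close to $t_0$. Put $v=u(t_0)^{-1}u(t)$ and $x_i=\chi_i(v)>0$. Near $F_0$, every flag outside $\mathcal C$ lies in a cell of larger dimension. By maximality, $v^{-1}F_0\in\mathcal C$.

Write $v=v'v''$, where $v''$ lies in the subgroup generated by the $\exp(\R e_i)$ with $i\in\theta$, and $\log v'$ only involves roots outside the span of these simple roots. Both factors are close to the identity, and $v''$ preserves $\mathcal C$ near $F_0$. Hence $v'^{-1}F_0\in\mathcal C$.

This decomposition commutes with conjugation by $A$. By (\ref{scale}), the component of $\log v'$ along a root $\sum n_i\alpha_i$ is $O(\prod x_i^{n_i})$. Therefore, as $t\to t_0$,
$$
\log v'=\sum_{i\notin\theta}x_ie_i+o\Big(\sum_{i\notin\theta}x_i\Big).
$$
Divide by $\sum_{i\notin\theta}x_i$ and take a limit. We find a nonzero combination of the $e_i$, $i\notin\theta$, which is tangent to $\mathcal C$ at $F_0$. This is a contradiction. \qed

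The second lemma is a classical use of Poincar\'e series.

\begin{lemma}\label{poincare}
Every $q\in\Q_C$ is a weak limit of elements of $\Q_{C+1}$, each invariant under a cocompact torsion free Fuchsian group.
\end{lemma}
\proof Use the disc model. Pulling back by $z\mapsto\lambda z$, with $\lambda<1$, does not increase the norm, and the result converges weakly to $q$ as $\lambda\to1$. Since all degrees are at least $2$, we may thus assume that the pointwise norm of $q$ at $x$ is $O(e^{-2d(0,x)})$. This function is integrable on $\HH$.

By residual finiteness, there are closed surface groups $\Gamma_j$ whose systoles $\sigma_j$ tend to infinity. Put $q^j=\sum_{\gamma\in\Gamma_j}\gamma^*q$. An orbit of $\Gamma_j$ has at most one point in the open disc $B(0,\sigma_j/2)$. The unit discs around its points are disjoint for large $j$. So the other terms add up to at most a constant times the integral of $e^{-2d(0,x)}$ outside $B(0,\sigma_j/2-1)$, which tends to $0$.

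Hence $\limsup\Vert q^j\Vert\leq C$, and $q^j$ converges to $q$ locally uniformly. \qed

\begin{thebibliography}{99}
\bibitem{A} L. Ahlfors, {\em Lectures on quasiconformal mappings.} Van Nostrand, 1966.
\bibitem{BH1} Y. Benoist, D. Hulin, {\em Cubic differentials and hyperbolic convex sets.} J. Differential Geom. {\bf 98} (2014).
\bibitem{BH2} Y. Benoist, D. Hulin, {\em Harmonic quasi-isometric maps between rank one symmetric spaces.} Ann. of Math. {\bf 185} (2017).
\bibitem{BCGGO} S. Bradlow, B. Collier, O. Garc\'{\i}a-Prada, P. Gothen, A. Oliveira, {\em A general Cayley correspondence and higher rank Teichm\"uller spaces.} arXiv:2101.09377.
\bibitem{C} S.-Y. Cheng, {\em Liouville theorem for harmonic maps.} Proc. Sympos. Pure Math. {\bf 36} (1980).
\bibitem{FG} V. Fock, A. Goncharov, {\em Moduli spaces of local systems and higher Teichm\"uller theory.} Publ. Math. Inst. Hautes \'Etudes Sci. {\bf 103} (2006).
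\bibitem{GLW} O. Guichard, F. Labourie, A. Wienhard, {\em Positivity and representations of surface groups.} arXiv:2106.14584.
\bibitem{H} N. Hitchin, {\em Lie groups and Teichm\"uller space.} Topology {\bf 31} (1992).
\bibitem{K} B. Kostant, {\em Lie group representations on polynomial rings.} Amer. J. Math. {\bf 85} (1963); {\em On Whittaker vectors and representation theory.} Invent. Math. {\bf 48} (1978).
\bibitem{KR} B. Kostant, S. Rallis, {\em Orbits and representations associated with symmetric spaces.} Amer. J. Math. {\bf 93} (1971).
\bibitem{L} F. Labourie, {\em Anosov flows, surface groups and curves in projective space.} Invent. Math. {\bf 165} (2006); arXiv:math/0401230.
\bibitem{LT} F. Labourie, J. Toulisse, {\em Quasicircles and quasiperiodic surfaces in pseudo-hyperbolic spaces.} Invent. Math. {\bf 233} (2023).
\bibitem{Li} Q. Li, {\em Harmonic maps for Hitchin representations.} Geom. Funct. Anal. {\bf 29} (2019).
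\bibitem{LM} Q. Li, T. Mochizuki, {\em Higgs bundles in the Hitchin section over non-compact hyperbolic surfaces.} Proc. London Math. Soc. (2024).
\bibitem{Lu} G. Lusztig, {\em Total positivity in reductive groups.} In Lie theory and geometry, Progr. Math. {\bf 123}, Birkh\"auser, 1994.
\bibitem{M} V. Markovic, {\em Harmonic maps and the Schoen conjecture.} J. Amer. Math. Soc. {\bf 30} (2017).
\bibitem{Mo} T. Mochizuki, {\em Asymptotic behaviour of certain families of harmonic bundles on Riemann surfaces.} J. Topol. {\bf 9} (2016).
\bibitem{RS} J. M. Riestenberg, P. Smillie, {\em Harmonic maps to Hadamard spaces and a universal higher Teichm\"uller space.} Preprint, 2025.
\bibitem{SS} N. Sagman, P. Smillie, {\em Unstable minimal surfaces in symmetric spaces of non-compact type.} arXiv:2208.04885.
\bibitem{SY} R. Schoen, S.-T. Yau, {\em Compact group actions and the topology of manifolds with nonpositive curvature.} Topology {\bf 18} (1979).
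\bibitem{S2} C. Simpson, {\em Higgs bundles and local systems.} Publ. Math. Inst. Hautes \'Etudes Sci. {\bf 75} (1992).
\bibitem{W} T. Y.-H. Wan, {\em Constant mean curvature surface, harmonic maps, and universal Teichm\"uller space.} J. Differential Geom. {\bf 35} (1992).
\end{thebibliography}
\end{document}
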